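\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\p}{\mathbb{P}}
\newcommand{\Gr}{\mathbb{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\NN}{\mathcal{N}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Congruences and the extremal cases of Zak's conjecture]{On first order Congruences of Lines and the extremal Cases of Zak's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
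We study the smooth varieties of codimension $c$ in $\p^N$, with $N-1=k(c-1)$, which are not $(k-2)$-normal. They lie on the boundary of Zak's conjecture on higher normality. Assuming that the $k$-secant lines fill up the space, and that they do not degenerate at a general point of the variety, we prove that these lines form a first order congruence. We deduce a complete classification, for all $k\ge3$ and all $c$: only the projected Severi varieties, the Palatini scrolls and the Peskine sixfolds occur.
\end{abstract}

\maketitle

\section{Introduction}

By a congruence we mean an $(N-1)$-dimensional family of lines in $\p^N$. It is of the first order if a general point lies on exactly one of its lines. A variety $X\subset\p^N$ is $j$-normal if $H^1(\II_X(j))=0$. The two notions meet in Severi's work \cite{S}: the only smooth surface in $\p^4$ which is not linearly normal is the projected Veronese surface, and its trisecants form a first order congruence. De Poi studied the surfaces with the latter property in \cite{DP}, and the threefolds with the analogous one in \cite{DP3}.

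Zak conjectured that, if $X$ has dimension $n$ and codimension $c$, then $H^i(\II_X(j))=0$ for $i\ge1$, $j\ge0$ and $i+j<n/(c-1)$. He also conjectured that the exceptions on the boundary $i+j=n/(c-1)$ can be classified, and he suggested looking for them among the focal loci of first order congruences (see the introduction of \cite{DM}). We are concerned with the boundary for $i=1$. Setting $k:=j+2$, it is given by
\begin{equation}\label{eq:bd}
N-1=k(c-1),
\end{equation}
and this is exactly the case in which the $k$-secant lines of $X$ are expected to form a congruence.

For $k=3$ the answer is Zak's classification of the Severi varieties \cite{Z}. For $k=4$ two smooth examples are known, see \cite{P}. A \emph{Palatini scroll} is a smooth threefold in $\p^5$ which is the degeneracy locus of a map $\OO^{\oplus4}\to\Omega_{\p^5}(2)$. A \emph{Peskine sixfold} is a smooth sixfold in $\p^9$ of the form $\{x\mid\rk\omega(x,\cdot,\cdot)\le6\}$, where $\omega$ is an alternating $3$-form in ten variables. Peskine and Van de Ven conjectured that there is no other example in $\p^5$. De Poi, Mezzetti and Sierra \cite{DMS} proved that any example there has a reducible triple curve. Peskine \cite{P} showed that the fundamental scheme of a Cohen--Macaulay irreducible first order congruence is never $(k-2)$-normal, where $k$ is its secant index.

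Our aim is to go in the opposite direction, from the failure of normality to the congruence. Let $B\subset\Gr(1,N)$ be the union of those irreducible components of the family of the $k$-secant lines of $X$ whose lines fill up $\p^N$. We make the following assumption:
\begin{itemize}
\item[$(*)$] \emph{$B$ is not empty, and the lines of $B$ through a general point $x\in X$ are exactly the $k$-secant lines through $x$ which are not contained in $X$.}
\end{itemize}
It takes the place of the irreducibility assumed in \cite{DP} and \cite{DP3}. It holds, for instance, if the $k$-secant lines not contained in $X$ generate an irreducible congruence of positive order, and the lines of this congruence which lie in $X$ do not cover $X$. It allows $B$ to be reducible and of any positive order.

\begin{theorem}\label{thm:one}
Let $X\subset\p^N$ be a smooth variety of codimension $c\ge2$ which satisfies \eqref{eq:bd} and $(*)$, with $k\ge3$. If $X$ is not $(k-2)$-normal, then
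\begin{enumerate}
\item $B$ is an irreducible first order congruence;
\item the lines of $B$ through a general point $x\in X$ fill up a $\p^c$, which meets $X$ in $x$ and in a smooth hypersurface of degree $k-1$ of this $\p^c$;
\item $h^1(\II_X(k-2))=1$ and $h^1(\II_X(k-1))=0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:two}
A variety as in Theorem~\ref{thm:one} which is not $(k-2)$-normal is one of the following:
\begin{enumerate}
\item a projected Severi variety, with $k=3$ and $c=2,3,5$ or $9$;
\item a Palatini scroll, with $k=4$ and $c=2$;
\item a Peskine sixfold, with $k=4$ and $c=3$.
\end{enumerate}
\end{theorem}

Thus, under $(*)$, the boundary case of Zak's conjecture for $i=1$ is settled in every dimension and codimension, without appeal to Hartshorne's conjecture. We have not been able to remove $(*)$, and we do not prove the vanishing predicted inside the boundary.

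The plan is the following. In Section~\ref{sec:gen} we interpolate a section of $\OO_X(k-2)$ along the secant lines. On the $(k-1)$-secants this is the construction of \cite{DMS}. On the $k$-secants we interpolate a vector field, which in the end is the section of $T_{\p^N}(k-2)$ considered in \cite{P}. Counting its zeros along a line shows first that the $(k-1)$-secants through a general point sweep out linear spaces, and then that the order is one. In Section~\ref{sec:cl} we compute the normal bundle of $X$ along its intersection with such a space, and we prove Theorem~\ref{thm:two}, treating separately $k=3$, $k=4$ and $k\ge5$.

\section{Notation and general results}\label{sec:gen}

The ground field is $\mathbb C$, and varieties are irreducible and projective. The points of $\p^N$ are the lines in a vector space $V$, and $\hat\ell\subset V$ is the subspace corresponding to a linear space $\ell$. In formulae, the same letter denotes a point and a vector representing it. Throughout, $X$ is smooth and satisfies \eqref{eq:bd} and $(*)$. We denote its degree by $d$ and its normal bundle by $\NN$, and we set
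$$
e:=c-1,\qquad\text{so that}\qquad N=ke+1,\quad n=(k-1)e.
$$
Since the $k$-secants fill up $\p^N$, no hypersurface of degree less than $k$ contains $X$.

\subsection{Aligned subschemes}
Let $\Hh_r$ be the projective scheme of the pairs $(\ell,Z)$, where $\ell$ is a line and $Z$ is an effective divisor of degree $r$ on $\ell$ which is a subscheme of $X$. Locally it is defined by $rc$ equations in a smooth variety of dimension $2N-2+r$. Hence
\begin{equation}\label{eq:dim}
\text{every component of $\Hh_r$ has dimension at least $2N-2-re$.}
\end{equation}
A component is \emph{filling} if its lines cover $\p^N$. For $p\in\p^N$, let $\Hh_r(p)$ be the subscheme where $p\in\ell$. Let $\Hh^{\mathrm o}_r(p)$ be its ordered version, in which $Z$ is written as $x_1+\dots+x_r$. We need the following case of the theorem of Gruson and Peskine.

\begin{theorem}[\cite{GP}]\label{thm:gp}
If $p$ is general, then $\Hh^{\mathrm o}_r(p)$ is empty or smooth of pure dimension $N-1-re$. The locus where two of the $x_i$ coincide has smaller dimension.
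\end{theorem}

The scheme $\Hh^{\mathrm o}_r(p)$ is finite and flat over $\Hh_r(p)$, and over the universal divisor on $\Hh_r(p)$. So these are smooth too. In particular, finitely many $k$-secant lines pass through $p$, and each of them meets $X$ in exactly $k$ reduced points.

\begin{lemma}\label{lem:free}
Let $(\ell,Z)$ be general in a filling component of $\Hh_r$. Then $Z=\ell\cap X$ is reduced, and each of its points is general in $X$. If $Z_0\subseteq Z$ has degree $r_0$, then $\Hh_{r_0}$ is smooth at $(\ell,Z_0)$. Moreover, the map from its universal line to $\p^N$ is a submersion at $(\ell,Z_0,q)$ for every $q\in\ell\setminus Z_0$.
\end{lemma}

\begin{proof}
That $Z=\ell\cap X$ is reduced follows from Theorem~\ref{thm:gp}. The tangent space to $\Hh_{r_0}$ at $(\ell,Z_0)$ is $H^0(M_{Z_0})$. Here $M_{Z_0}\subset N_{\ell/\p^N}$ is the sheaf of the sections whose value at each $x\in Z_0$ lies in the image of $T_xX$. It has rank $N-1$ and degree $N-1-r_0e$.

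As the component is filling, $M_Z$ is generically generated by global sections, and so is the larger sheaf $M_{Z_0}$. On $\p^1$ this implies that they are globally generated. Therefore $h^0(M_{Z_0})=2N-2-r_0e$, which gives the smoothness by \eqref{eq:dim}. Generation at $q$ gives the submersion. Generation at $x\in Z$ shows that $x$ moves in all the directions of $T_xX$.
\end{proof}

Let $T$ be the union of the filling components of $\Hh_k$, with the reduced structure. It has pure dimension $N-1$, and it maps birationally onto $B$. Let
$$
T^\bullet:=\{(\ell,Z,y)\mid(\ell,Z)\in T,\ y\in Z\}
$$
be its universal divisor. Every component of $T^\bullet$ has dimension $N-1$ and dominates $X$.

\subsection{Interpolation along the secant lines}
Let $s\in H^0(\OO_X(k-2))$. For $(\ell,Z')\in\Hh_{k-1}$, there is a unique form $F_{Z'}$ of degree $k-2$ on $\ell$ which agrees with $s$ on $Z'$. Likewise, for $(\ell,Z)\in\Hh_k$, there is a unique homogeneous polynomial map $w_Z\colon\hat\ell\to\hat\ell$ of degree $k-1$ such that
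$$
w_Z(q)=s(q)\,q\qquad\text{on the scheme }Z.
$$
As the pairs vary, $F$ and $w$ are regular sections of $\OO(k-2)$ and of $V\otimes\OO(k-1)$ on the respective universal lines.

\begin{definition}
A pair $(\ell,Z)\in\Hh_k$ is \emph{special} for $s$ if $s|_Z$ is not the restriction of a form of degree $k-2$ on $\ell$.
\end{definition}

We write $g_Z$ for an equation of $Z$ on $\ell$. If $(\ell,Z)\in\Hh_k$ and $y\in Z$, then
\begin{equation}\label{eq:u}
w_Z(q)-F_{Z-y}(q)\,q=g_{Z-y}(q)\,u,\qquad\text{with } u\in\hat y,
\end{equation}
and $u\neq0$ if and only if $(\ell,Z)$ is special. Indeed, the left hand side has degree $k-1$ and vanishes on $Z-y$, so it has this form for some $u\in\hat\ell$. Since $q\wedge w_Z(q)=g_{Z-y}(q)\,q\wedge u$ vanishes on $Z$, we have $u\in\hat y$. Finally, $u=0$ means that $F_{Z-y}$ agrees with $s$ on $Z$. In particular, for a special pair, $q$ and $w_Z(q)$ span $\hat\ell$ whenever $q\notin Z$.

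\begin{proposition}\label{prop:sp}
If the general member of some component of $T$ is not special for $s$, then $s$ is the restriction of a form on $\p^N$.
\end{proposition}

\begin{proof}
Let $(\ell,Z)$ be such a general member, and let $y\in Z$. The fibres of the universal line of $\Hh_{k-1}$ over $\p^N$ are complete, so $F$ is locally constant on them. By Lemma~\ref{lem:free}, near $(\ell,Z-y,q)$ it descends to a germ $F^y$ of holomorphic section of $\OO_{\p^N}(k-2)$, for each $q\in\ell\setminus(Z-y)$.

Let $q\in\ell\setminus Z$. The lines of $T$ near $(\ell,Z)$ cover a neighbourhood of $q$, and on each of them the $k$ interpolating forms coincide. So the germ $F^y$ at $q$ does not depend on $y$. Hence the $F^y$ glue to a holomorphic section on a neighbourhood of the whole line $\ell$.

This section restricts to a form of degree $k-2$ on every line close to $\ell$. So, in affine coordinates centred at $q$, its Taylor terms of degree greater than $k-2$ vanish on an open set of directions, and therefore they vanish. Thus it agrees near $q$ with a form $G$ on $\p^N$. On the lines of $T$ near $\ell$, the form $G$ is the interpolating one. So $G=s$ on an open subset of $X$.
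\end{proof}

\emph{From now on, we fix a section $s\in H^0(\OO_X(k-2))$ which is not the restriction of a form.} Then the general member of every component of $T$ is special.

\subsection{The lines through a general point of $X$}

\begin{lemma}\label{lem:x}
Let $x\in X$ be general.
\begin{enumerate}
\item\label{x1} If $(\ell,Z)\in\Hh_k$, $x\in Z$ and $\ell\not\subset X$, then $(\ell,Z)\in T$.
\item\label{x2} If $(\ell,Z)\in T$ and $x\in Z$, then $F_{Z-x}(x)\neq s(x)$, and $\ell\cap X$ is a reduced point at $x$.
\item\label{x3} If $(\ell,Z,y)\in T^\bullet$, $x\in\ell$ and $F_{Z-y}(x)=s(x)$, then $x\in Z-y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{x1}) Take a component of the universal divisor of $\Hh_k$ through $(\ell,Z,x)$. It has dimension at least $N-1$ by \eqref{eq:dim}, and it is generically finite over its image in $\Gr(1,N)$. Since $x$ is general, it dominates $X$, so this image lies in $B$ by $(*)$. By dimension the image is a component of $B$, and its lines fill up $\p^N$.

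(\ref{x2}) On $T^\bullet$ consider $\theta:=s(y)-F_{Z-y}(y)$, a section of the pull-back of $\OO_X(k-2)$. It does not vanish identically on any component. So its zero locus meets the fibre over $x$ in dimension at most $e-1$. The components of this fibre are complete of dimension $e$, and $\theta$ is constant on each of them. Hence $\theta$ has no zeros on the fibre. In particular, $x$ is a simple point of $Z$.

By $(*)$ we have $\ell\not\subset X$. Suppose that $\ell$ is tangent to $X$ at $x$, and take $z\in Z-x$. Then $(\ell,Z-z+x)$ is in $T$ by (\ref{x1}), and it has $x$ as a double point. We have just excluded this.

(\ref{x3}) Again $\ell\not\subset X$. If $x\notin Z-y$, then $(\ell,Z-y+x)\in T$ by (\ref{x1}), and this contradicts (\ref{x2}).
\end{proof}

The next lemma will be used twice to count zeros.

\begin{lemma}\label{lem:ord}
Let $\ell$ be a line through a general point $x\in X$. Let $\Delta$ be a smooth curve with morphisms $b\mapsto(\ell_b,Z_b)\in T$ and $b\mapsto q(b)\in\ell\cap\ell_b$, the latter not constant. Suppose that $q(b_0)=x\in Z_{b_0}$. Let $\psi$ be a regular function on the surface $\{(b,z)\mid z\in\ell_b\}$ near $(b_0,x)$, which vanishes on the divisor formed by the $Z_b$. Then the order of $\psi(b,q(b))$ at $b_0$ is at least the multiplicity of $b_0$ in $q^*(x)$.
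\end{lemma}

\begin{proof}
By Lemma~\ref{lem:x}(\ref{x2}), some local section $f$ of $\II_X$ has a simple zero on $\ell_{b_0}$ at $x$. Then $f$ is a local equation of the divisor formed by the $Z_b$, so it divides $\psi$. It remains to note that $f|_\ell$ vanishes at $x$.
\end{proof}

\subsection{The linear spaces of $(k-1)$-secants}

\begin{proposition}\label{prop:lin}
Let $p\in\p^N$ be general, and let $(\ell_0,Z_0,y)\in T^\bullet$ with $p\in\ell_0$. Let $\Sigma$ be the component of $\Hh_{k-1}(p)$ containing $(\ell_0,Z_0-y)$. Then the lines of $\Sigma$ fill up a linear space $C\cong\p^{e+1}$. The scheme $X\cap C$ is the disjoint union of a smooth hypersurface $\Gamma\subset C$ of degree $k-1$ and of finitely many reduced points, one of which is $y$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:gp}, $\Sigma$ is smooth of dimension $e$. Let $T_0$ be the component of $T^\bullet$ containing $(\ell_0,Z_0,y)$. Removing the marked point maps $T_0$ into a filling component of $\Hh_{k-1}$, and this component contains $\Sigma$. Let $U$ be its universal line, and let $U\to Y\to\p^N$ be the Stein factorization. The section $F$ descends to $Y$. The universal line $\Lambda_0$ of $T_0$ maps to $Y$, and this map is dominant and generically finite.

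Take a general $(\ell,Z')\in\Sigma$. It is general in its component of $\Hh_{k-1}$, and it gives a lifting $\ell\to Y$. Let $\Delta$ be the normalization of the component of $\ell\times_Y\Lambda_0$ through the point $(\ell_0,Z_0,y,p)$. It is a complete curve, with a finite map $q\colon\Delta\to\ell$ and a map $b\mapsto(\ell_b,Z_b,y_b)$ to $T_0$. By construction,
$$
q(b)\in\ell_b\qquad\text{and}\qquad F_{Z_b-y_b}(q(b))=F_{Z'}(q(b)).
$$
Consider the section
$$
v(b):=w_{Z_b}(q(b))-F_{Z_b-y_b}(q(b))\,q(b)
$$
of $V\otimes q^*\OO_\ell(k-1)$. Suppose that $q(b_0)=x\in Z'$. Then $x$ is general in $X$ and $F_{Z'}(x)=s(x)$. By Lemma~\ref{lem:x}, $x$ lies in $Z_{b_0}-y_{b_0}$ and is a simple point of $Z_{b_0}$. So \eqref{eq:u} and Lemma~\ref{lem:ord} show that $v$ vanishes on the divisor $q^*Z'$.

As $Z'$ has degree $k-1$, the quotient $v/q^*g_{Z'}$ is a regular map from $\Delta$ to $V$. Hence it is constant. By \eqref{eq:u}, its value at a general $b$ is a non-zero vector of $\hat y_b$. Therefore \emph{$y_b=y$ for all $b$}.

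The $\ell_b$ are thus the lines through $y$ in the plane $\Pi:=\langle\ell,y\rangle$. The divisors $Z_b-y$ sweep out a curve $D\subset X\cap\Pi$ of degree at least $k-1$. Its degree is exactly $k-1$, because only finitely many $k$-secants pass through $p$. The lines of $\Pi$ through $p$, together with their intersections with $D$, form a curve in $\Sigma$ which joins $(\ell_0,Z_0-y)$ to $(\ell,Z')$.

Consider the finite map from $\Sigma$ to the $\p^{N-1}$ of the lines through $p$. It is an immersion at $(\ell_0,Z_0-y)$, and it sends the curve just found isomorphically onto a line. So $[\ell]$ lies in the embedded tangent space to $\Sigma$ at $(\ell_0,Z_0-y)$. Since $\ell$ is general, the image of $\Sigma$ is this $\p^e$. The map $\Sigma\to\p^e$ is finite and birational, hence an isomorphism.

The lines of $\Sigma$ therefore fill up a space $C\cong\p^{e+1}$. The universal divisor on $\Sigma$ is a hypersurface $\Gamma\subset C$ of degree $k-1$, which is smooth by Theorem~\ref{thm:gp}. The residual scheme of $\Gamma$ in $X\cap C$ parametrizes the ways of adding a point to a member of $\Sigma$. By the same theorem it is finite, reduced and disjoint from $\Gamma$.
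\end{proof}

We call the isolated points of $X\cap C$ the \emph{residual points} of $C$, and we write $\Gamma=\Gamma(C)$. Note that $\Gamma$ is irreducible.

All the lines of $C$ are $(k-1)$-secant. So the construction gives $C$ again if $p$ is replaced by another general point of $C$. Consequently $C$ depends only on $(\ell_0,Z_0,y)$, and we denote it by $C(\ell_0,y)$. These spaces form a family $\CC$, possibly reducible. Finitely many of them pass through a general point, so $\CC$ has pure dimension $N-e-1=n$. If $C$ is general in a component of $\CC$ and $y$ is a residual point, a general line of $C$ through $y$ gives a general member of a component of $T^\bullet$. In particular $y$ is general in $X$. Since $\dim\CC=n$, a general point of $X$ is residual for finitely many of these spaces.

\begin{proposition}\label{prop:res}
The general member $C$ of any component of $\CC$ has exactly one residual point.
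\end{proposition}

\begin{proof}
Suppose that $y_1\neq y_2$ are residual points. Take a general $x\in\Gamma(C)$, and set $\ell_i:=\langle x,y_i\rangle$ and $C_i:=C(\ell_i,x)$. Then $x$ is a residual point of $C_i$, so $T_xC_i\to\NN_x$ is an isomorphism.

The pairs $(C',x')$ with $C'\in\CC$ and $x'\in\Gamma(C')$ form a family of dimension $n+e$ which dominates $X$, and $(C,x)$ is general in it. So its fibre over $x$ has a unique component $\FF$ through $C$, and $\dim\FF=e$. For general $C'\in\FF$, the image of $T_xC'$ in $\NN_x$ has dimension one. This defines a rational map $\nu$ from $\FF$ to the $\p^e$ of the normal directions at $x$.

For $i=1,2$ consider the rational map
$$
\alpha_i\colon\Gamma(C_i)\dashrightarrow\FF,\qquad z\longmapsto C(\langle x,z\rangle,z),
$$
which sends $y_i$ to $C$. The composition $\nu\circ\alpha_i$ is the projection from $x$, which is finite of degree $k-1$. Two points $z\neq z'$ of a general fibre of this projection have different images under $\alpha_i$. Indeed, $z$ is residual in $\alpha_i(z)$, while it lies on $\Gamma(\alpha_i(z'))$. Hence $\alpha_i$ is birational.

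For fixed $x$ there are finitely many possibilities for $C_i$, and $C$ is general in $\FF$. So the fibre of $\nu$ through $C$ consists of the $k-1$ spaces $C(\ell_i,z)$, with $z\in\ell_i\cap\Gamma(C_i)$, and this holds for both values of $i$. Since $k\ge3$, this fibre contains a space $C'\neq C$. Then $C'$ contains $\ell_1$ and $\ell_2$, and $y_1\in\Gamma(C')$. Therefore the plane $\langle\ell_1,\ell_2\rangle\subset C$ meets $\Gamma(C')$ in a curve through $y_1$. This is absurd, because $y_1$ is isolated in $X\cap C$.
\end{proof}

\begin{corollary}\label{cor:x}
If $x\in X$ is general, $(\ell,Z)\in T$ and $x\in\ell$, then $x\in Z$.
\end{corollary}

\begin{proof}
Each component of the fibre of $T^\bullet$ over $x$ has dimension $e$ and contains a general member of a component of $T^\bullet$. So it consists of the lines through $x$ in a general space $C\in\CC$ having $x$ as residual point. By Proposition~\ref{prop:res}, all these lines meet $X$ in a scheme of length exactly $k$.

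Suppose that $x\notin Z$, and take $z\in Z$. By $(*)$ and Lemma~\ref{lem:x}(\ref{x1}), the triple $(\ell,Z-z+x,x)$ belongs to this fibre. But $\ell\cap X$ contains $Z+x$, which has length $k+1$.
\end{proof}

\subsection{The order of the congruence}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Let $p$ be general, and let $(\ell,Z)$ and $(\ell',Z')$ be members of $T$ through $p$. Let $\Lambda$ be the universal line of $T$. Let $\Delta$ be the normalization of the component of $\ell\times_{\p^N}\Lambda$ through $(\ell',Z',p)$. It is a complete curve, with a finite map $q\colon\Delta\to\ell$ and a map $b\mapsto(\ell_b,Z_b)$ to $T$. Consider the section
$$
\delta(b):=w_{Z_b}(q(b))-w_Z(q(b))
$$
of $V\otimes q^*\OO_\ell(k-1)$.

Suppose that $q(b_0)=x\in Z$. Then $x\in Z_{b_0}$ by Corollary~\ref{cor:x}. Extend $s$ to a local section $\tilde s$ of $\OO_{\p^N}(k-2)$ near $x$. Then $w_{Z_b}(z)-\tilde s(z)z$ vanishes on $Z_b$, and $w_Z(z)-\tilde s(z)z$ vanishes at $x$. By Lemma~\ref{lem:ord}, $\delta$ vanishes on the divisor $q^*Z$. Since $Z$ has degree $k>k-1$, we get $\delta=0$.

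Hence $w_{Z'}(p)=w_Z(p)$. This vector and $p$ span both $\hat\ell$ and $\hat\ell'$, so $\ell=\ell'$. Thus $B$ has order one. It is irreducible, because each of its components has positive order. This proves (1).

Let $x\in X$ be general. As $\Lambda\to\p^N$ is birational, its fibre over $x$ is connected. By Corollary~\ref{cor:x} and its proof, this fibre consists of the lines through $x$ in the spaces having $x$ as residual point. We will see in a moment that there is only one such space.

Every section of $\OO(m)$ on $\Lambda$ comes from $\p^N$. Any section of $\OO_X(k-1)$ can be interpolated along the members of $T$, so it is the restriction of a form. Hence $X$ is $(k-1)$-normal. For the same reason $w$ is a polynomial map $V\to V$ of degree $k-1$. So
$$
W_s(q):=q\wedge w(q)
$$
is a form of degree $k$ with values in $\bigwedge^2V$, which vanishes on $X$. On the line of a special pair $(\ell,Z)\in T$ it is the product of $g_Z$ and a Pl\"ucker vector of $\ell$. If $\ell$ passes through $x$, the derivative of $W_s$ at $x$ along $\ell$ is therefore a Pl\"ucker vector of $\ell$. It follows that $\ell$ is determined by its direction in $\NN_x$. A space having $x$ as residual point already contains a line in every normal direction, so this space is unique. This proves (2).

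Finally, the coordinates of $W_s$ have no common factor. Indeed, on a general line of $B$ such a factor would vanish at a point of $Z$. It would then vanish on $X$, and so it would have degree $k$. This would force all the general lines of $B$ to coincide.

Now let $s'$ be another section of $\OO_X(k-2)$. Then $W_{s'}$ is proportional to $W_s$ at the general point and has the same degree. Hence $W_{s'}=\lambda W_s$ with $\lambda\in\mathbb C$. So no member of $T$ is special for $s'-\lambda s$, and this section is the restriction of a form by Proposition~\ref{prop:sp}. This proves (3).
\end{proof}

\section{The extremal varieties}\label{sec:cl}

We keep the assumptions of Theorem~\ref{thm:one}, with $X$ not $(k-2)$-normal. Let $C$ be a general member of $\CC$, and set $\Gamma:=\Gamma(C)$. We denote all the hyperplane classes by $h$.

\subsection{Numerical formulae}
We will use the theorem of Barth and Larsen \cite{L}. It says that $\pi_i(\p^N,X)=0$ for $i\le2n-N+1$. Consequently $H^i(\p^N,\Z)\to H^i(X,\Z)$ is an isomorphism for $i\le2n-N$. In our case
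$$
2n-N=(k-2)e-1.
$$

Near $\Gamma$ we have $X\cap C=\Gamma$ as schemes. So there is an exact sequence of vector bundles on $\Gamma$
\begin{equation}\label{eq:exc}
0\to\OO_\Gamma(k-1)\to\NN|_\Gamma\to E\to0,
\end{equation}
where $E:=T_{\p^N}|_\Gamma/(T_X+T_C)$ has rank $e$.

\begin{proposition}\label{prop:ul}
There is an exact sequence on $C$
$$
0\to\OO_C^{\oplus n}\to\OO_C(1)^{\oplus n}\to E\to0.
$$
Let $m\le e$, and suppose that $c_i(E)$ is a rational multiple of $h^i$ for all $i\le m$. Then, setting $z:=\exp(h)$, in degrees at most $m$ we have
\begin{equation}\label{eq:ch}
\ch(E)=n\,\frac{z-1}{1-z^{1-k}}=n\,z^{k/2}\,\frac{\sinh(h/2)}{\sinh((k-1)h/2)}.
\end{equation}
In particular, if $m\ge1$, then $c_1(E)=\frac{ek}2h$.
\end{proposition}

\begin{proof}
The bundle $N_{C/\p^N}=\OO_C(1)^{\oplus n}$ surjects onto $E$. The kernel $K$ is locally free of rank $n$, and its degree is $n-e(k-1)=0$.

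The spaces of $\CC$ fill up $\p^N$, so the characteristic map $T_C\CC\otimes\OO_C\to N_{C/\p^N}$ is generically an isomorphism. When $C$ moves in $\CC$, the hypersurface $\Gamma$ moves inside $X$. Hence this map factors through $K$. An injective map between bundles of the same rank and degree on $C$ is an isomorphism, and we obtain the sequence.

Formula \eqref{eq:ch} now follows from the Grothendieck--Riemann--Roch theorem for the divisor $\Gamma\subset C$.
\end{proof}

We also need the following multiple point formula. In codimension two it is due to Ran \cite{R}; for zero loci of sections of vector bundles, see \cite{Br}.

\begin{lemma}\label{lem:prod}
Suppose that $c_i(\NN)=c_ih^i$, with $c_i\in\Z$, for all $i\le c$, where $c_c=d$. Set $\varepsilon(t):=\sum_{i=0}^c(-1)^ic_{c-i}t^i$. Then $\varepsilon(r)>0$ for $r=0,\dots,k-1$, and
$$
\prod_{r=0}^{k-1}\varepsilon(r)=k!,\qquad\varepsilon(k-1)=1.
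$$
\end{lemma}

\begin{proof}
Let $p$ be general. Let $d_r$ be the degree of $\Hh^{\mathrm o}_r(p)$ with respect to the hyperplane class of the $\p^{N-1}$ of the lines through $p$. Then $d_0=1$ and $d_r>0$ for $r\le k$. Moreover $d_k=k!$, because $B$ has order one.

Let $L_r$ be the universal line of $\Hh^{\mathrm o}_r(p)$; its degree with respect to $h$ is $d_r$. The inverse image of $X$ in $L_r$ contains the universal divisor $D$. The residual scheme is $\Hh^{\mathrm o}_{r+1}(p)$, which is smooth of codimension $c$. Both $D$ and $rh$ have degree $r$ on the fibres and are trivial on the section given by $p$, so $D\sim rh$. The residual intersection theorem \cite[Theorem~9.2]{Fu} gives, in homology,
$$
[\Hh^{\mathrm o}_{r+1}(p)]=dh^c-\sum_{i\ge1}(-1)^{i-1}c_{c-i}(\NN)D^i=\varepsilon(r)h^c.
$$
Hence $d_{r+1}=\varepsilon(r)d_r$. The same computation on $C$, with $D=\Gamma$, shows that $\varepsilon(k-1)$ is the number of residual points of $C$, which is one.
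\end{proof}

\subsection{Case $k=3$}
Here $X$ is nondegenerate and not linearly normal, and $3n=2(N-1)$. So it is an isomorphic projection of a Severi variety in $\p^{N+1}$. By Zak's theorem \cite[Chapter~IV]{Z}, the latter is the Veronese surface, the Segre variety $\p^2\times\p^2$, the Grassmannian $\Gr(1,5)$, or the $E_6$-variety of dimension $16$.

\subsection{Case $k=4$}
Now $N=4e+1$, $n=3e$, and $\Gamma$ is a cubic.

\begin{lemma}
We have $e\le3$.
\end{lemma}

\begin{proof}
We use an integrality condition of Schwarzenberger's type. By the theorem of Barth and Larsen, $c_i(\NN)$ is a multiple of $h^i$ for $i\le e-1$. So \eqref{eq:exc} and \eqref{eq:ch} determine $\ch(\NN)$ in these degrees. By the same theorem, a linear embedding $\p^{e-1}\subset\p^N$ is homotopic to a continuous map $\lambda\colon\p^{e-1}\to X$. Then
$$
\ch(\lambda^*\NN)=z^3+\frac{3e\,z^3}{1+z+z^2}.
$$
The Chern character identifies the topological $K$-ring of $\p^{e-1}$ with $\Z[z]/(z-1)^e$. Hence $3e$ belongs to the ideal of $\Z[z]$ generated by $1+z+z^2$ and $(z-1)^e$.

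Substitute for $z$ a primitive cube root of unity $\zeta$. We find that $(\zeta-1)^e$ divides $3e$ in $\Z[\zeta]$. As $(\zeta-1)^2$ is associated to $3$, the number $3^{\lceil e/2\rceil-1}$ divides $e$. This fails for $e=4$. It also fails for $e\ge5$, where $3^{\lceil e/2\rceil-1}>e$.
\end{proof}

\begin{theorem}
If $k=4$, then $X$ is a Palatini scroll or a Peskine sixfold.
\end{theorem}

\begin{proof}
Suppose first that $e=1$. The plane $C$ meets $X$ in the cubic $\Gamma$, with excess bundle $E$, and in one reduced point. So $d=\deg E+1=7$, by Proposition~\ref{prop:ul}. By Okonek's classification \cite{O}, a smooth nondegenerate threefold of degree $7$ in $\p^5$ is either arithmetically Cohen--Macaulay or a Palatini scroll. Since $X$ is not $2$-normal, it is a Palatini scroll.

Let now $e\ge2$. Then the Picard group of $X$ is generated by $h$. By \eqref{eq:exc} and Proposition~\ref{prop:ul}, $c_1(\NN)=(2e+3)h$, that is,
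$$
K_X=-(2e-1)h.
$$
By Kodaira vanishing, $R:=\bigoplus_tH^0(\OO_X(t))$ is a Gorenstein ring. Its Hilbert series is $H(t)/(1-t)^{3e+1}$, where $H$ is a palindromic polynomial of degree $e+2$.

No cubic contains $X$. Since $3n>2(N-1)$, the variety $X$ is linearly normal by Zak's theorem \cite{Z}. Together with Theorem~\ref{thm:one}(3), this gives
$$
H(t)\equiv(1-t)^{-e-1}+t^2(1-t)^{3e+1}\pmod{t^4}.
$$
For $e=3$ we get $H(t)=1+4t+11t^2+10t^3+\cdots$, which is not palindromic of degree $5$. Therefore $e=2$, and $H(t)=1+3t+7t^2+3t^3+t^4$.

Let $S$ be the coordinate ring of $\p^9$, and let $G_\bullet$ be the minimal free resolution of $R$ over $S$, with differential $\partial$. It has length three. Since $\Ext^3_S(R,S(-7))\cong R$, we have $G_{3-i}\cong G_i^*(-7)$. There are no relations of degree at most two. So the generators of $G_1$, $G_2$ and $G_3$ have degrees at least $3$, $4$ and $5$, respectively. By duality, those of $G_0$, $G_1$ and $G_2$ have degrees at most $2$, $3$ and $4$. From
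$$
(1-t)^3H(t)=1+t^2-10t^3+10t^4-t^5-t^7
$$
we conclude that the resolution is
$$
0\to S(-7)\oplus S(-5)\to S(-4)^{\oplus10}\xrightarrow{\ M\ }S(-3)^{\oplus10}\to S\oplus S(-2)\to R\to0.
$$

We may take $M$ skew-symmetric, by the argument of Buchsbaum and Eisenbud \cite{BE}. Namely, lift the multiplication of $R$ to a chain map $G_\bullet\otimes G_\bullet\to G_\bullet$, and make it graded commutative by averaging. Compose it with a map $G_3\to S(-7)$ representing a generator of the $R$-module $\Ext^3_S(R,S(-7))$. The resulting pairing induces an isomorphism $R\to\Ext^3_S(R,S(-7))$, so it is perfect by minimality. For $a,b\in G_2$ we have $ab\in G_4=0$, whence $\partial a\cdot b=-\partial b\cdot a$.

Since $X$ is $3$-normal, the ten linear forms which give the map $G_1\to S(-2)$ are a basis of $V^*$. Using them, we identify $G_1$ with $V^*\otimes S(-3)$, and hence $G_2$ with $V\otimes S(-4)$. Then $M(x)$ is a skew form on $V$, linear in $x$, with $x$ in its kernel. Thus $\omega(x,u,u'):=M(x)(u,u')$ is an alternating $3$-form.

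At a point $x\notin X$ the fibre of $G_\bullet$ is exact, so $M(x)$ has rank $8$. At a point $x\in X$ its homology groups have dimensions $1,3,3,1$, so $M(x)$ has rank $6$. Hence $X$ is the Peskine sixfold of $\omega$.
\end{proof}

\subsection{Case $k\ge5$}
The following result completes the proof of Theorem~\ref{thm:two}.

\begin{theorem}
The case $k\ge5$ does not occur.
\end{theorem}

\begin{proof}
We have $2e\le2n-N$, so $c_i(\NN)\in\Z h^i$ for $i\le e$. Moreover $c_c(\NN)=dh^c$ by the self-intersection formula. So Lemma~\ref{lem:prod} applies.

By \eqref{eq:exc} we can write $c_i(E)=a_ih^i$, with $a_i\in\Z$. Set $P(t):=\sum_{i=0}^e(-1)^ia_{e-i}t^i$. By \eqref{eq:exc} again, $\varepsilon(t)-(k-1-t)P(t)$ is constant. Since $\varepsilon(k-1)=1$, we get
\begin{equation}\label{eq:eps}
\varepsilon(t)=(k-1-t)P(t)+1.
\end{equation}

We record three properties of $P$.
\begin{itemize}
\item $P(r)\ge0$ for $r=0,\dots,k-2$. This follows from $\varepsilon(r)>0$.
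\item $P(k-t)=(-1)^eP(t)$. Indeed, by \eqref{eq:ch} the roots of $P(t+k/2)$ have vanishing power sums in all the odd degrees up to $e$.
\item $P(0)>1$. Indeed, $c_e(E)=\sum_ic_i(E(-1))h^{e-i}$, and $E(-1)$ is globally generated, with first Chern class $\frac{e(k-2)}2h$.
\end{itemize}

Split $\{1,\dots,k-1\}$ into the set $I$ of the zeros of $P$ and its complement $J$. Both are invariant under $r\mapsto k-r$. The integer $\pi:=\prod_{r\in I}r$ divides $P(0)$, and $\prod_{r\in J}(k-r)=(k-1)!/\pi$. Since $\varepsilon(r)=1$ for $r\in I$, Lemma~\ref{lem:prod} becomes
$$
k=\Bigl((k-1)\frac{P(0)}\pi+\frac1\pi\Bigr)\prod_{r\in J}\frac{\varepsilon(r)}{k-r}.
$$
The first factor is greater than $k-1$. By \eqref{eq:eps}, each of the others is either $1$ or at least $3/2$. As $\frac32(k-1)>k$, they are all equal to $1$. Then $1/\pi$ is an integer, so $\pi=1$ and $P(0)=1$. This is a contradiction.
\end{proof}

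\subsection{Final remarks}
Assumption $(*)$ holds for the known examples. Let $\Sigma$ be a Cohen--Macaulay irreducible first order congruence, with smooth fundamental scheme $X$ and secant index $k\ge3$, in the sense of \cite{P}. Peskine proves that \eqref{eq:bd} holds, that $X$ is connected and not $(k-2)$-normal, and that $\Sigma$ is the family of the $k$-secant lines of $X$. He also proves that the map from the exceptional divisor of the blow-up of $X$ to $\Sigma$ is ramified only over a divisor of $X$. The lines of $\Sigma$ contained in $X$ lie in this divisor, so $(*)$ is satisfied.

By \cite{P}, this applies to the projected Severi varieties, to the general Palatini scroll and to the general Peskine sixfold. So all the cases of Theorem~\ref{thm:two} occur. The theorem also shows that there is no other congruence of this kind, as conjectured in \cite{P}.

Apart from the fact that $B$ is not empty, we used $(*)$ only in Lemma~\ref{lem:x} and Corollary~\ref{cor:x}. Thus any further smooth variety on the boundary of Zak's conjecture, with $i=1$ and $j\ge1$, must have one of three properties: its $k$-secants do not fill up the space, or it is covered by a family of $k$-secants of order zero whose general line is not contained in it, or it is covered by lines of $B$ contained in it.

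\end{document}
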